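\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Wick#1{\mathord{{:}{#1}{:}}}
\def\scal#1{\langle #1\rangle}
\def\one{\mathbf 1}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\CC{\mathcal C}
\def\CE{\mathcal E}
\def\CG{\mathcal G}
\def\CK{\mathcal K}
\def\CL{\mathcal L}
\def\CN{\mathcal N}
\def\CS{\mathcal S}
\def\CT{\mathcal T}
\def\dd{\mathfrak d}
\def\eps{\varepsilon}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{A dichotomy for the laws of solutions to parabolic SPDEs}
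\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hairer, Kusuoka and Nagoji found a power-counting condition under which the fixed-time law of a singular SPDE is singular with respect to the Gaussian law of its linearisation. We prove a necessary and sufficient condition that takes all cancellations into account. For systems with polynomial Fourier multiplier nonlinearities in the classical or Da Prato--Debussche regime, the two laws are equivalent if an explicit series converges and singular if it diverges. In the remaining subcritical regime, under the hypothesis of those authors, we extend their theorem to multipliers without a sign and obtain singularity with respect to every Gaussian measure. Applications include the exact threshold for the stochastic Navier--Stokes equations in all dimensions, and the $\Phi^4_3$-measure.
\end{abstract}

\maketitle
\tableofcontents

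\section{Introduction}

We determine when the solution of a parabolic SPDE, observed at one time, can be told apart from the solution of the linearised equation. The equations have the form
\begin{equation}\label{e:SPDE}
\CL u+F(u)=q(D)\eta\quad\text{on }\R_+\times\T^d,\qquad \CL=\partial_t+\lambda(D).
\end{equation}
Here $\eta$ is space-time white noise, $\lambda(D)$ and $q(D)$ are elliptic Fourier multipliers, $\lambda$ has order $\sigma>0$, and $F$ is a Wick polynomial in Fourier multipliers of $u$. Let $Z$ be the stationary solution for $F=0$, and let $\mu$ be the law of $Z(t)$.

Hairer, Kusuoka and Nagoji \cite[Theorem~3.9]{HKN}, building on \cite{Hai17}, treated the nonlinearity $F(u)=\scal\nabla^{n_0}\prod_i\scal\nabla^{n_i}u$. Let $\theta$ be the number of derivatives by which $Y=\CL^{-1}F(Z)$ is smoother than $Z$. They show that the law of $u(t)$ is singular with respect to $\mu$ if $0<\theta\le d/2$. They require every factor of $F$ to be distribution-valued, and they take as a hypothesis that $u-Z+Y$ is smoother than $Y$. For other multipliers their argument needs a lower bound on one particular constant. This bound fails for the Burgers and Navier--Stokes nonlinearities, and Coe, Hairer and Tolomeo \cite{CHT} showed that power counting gives the wrong answer for the latter.

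Let $\CG_0$ be the generator of $Z$ and let $\Div_\mu$ be the Gaussian divergence. Our first result, Theorem~\ref{thm:A}, may be summarised as follows:
\begin{equation}\label{e:rule}
\begin{array}{c}
\text{\it The law of $u(t)$ is equivalent to $\mu$ if $\CG_0^{-1}\Div_\mu F\in L^2(\mu)$,}\\
\text{\it and it is singular with respect to $\mu$ otherwise.}
\end{array}
\end{equation}
The condition is the convergence of the series $\CK$ in \eqref{e:K}. Formally, $\CG_0^{-1}\Div_\mu F$ is the first-order correction to the invariant density, so first-order perturbation theory decides the question even when its leading terms cancel. The theorem concerns the actual solutions, at every positive time. It allows systems, sums of monomials, multipliers without a sign, and function-valued factors. The last case was left open in \cite[Remark~3.8]{HKN}.

\begin{rem}
We prove \eqref{e:rule} when the equation can be solved classically or by the method of Da Prato and Debussche \cite{DPD}, see Assumption~\ref{ass:DPD}. We do not prove it in the entire subcritical regime. There our second result, Theorem~\ref{thm:B}, assumes an expansion of the solution, as \cite{HKN} does. It contains \cite[Theorem~3.9]{HKN}, recovers the coupling constant from $u(t)$, and gives singularity with respect to all Gaussian measures. It also gives a converse when the remainder is regular in time. Outside Assumption~\ref{ass:DPD}, the case in which $\theta\le d/2$ and the leading terms cancel remains open.
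\end{rem}

As an application, consider the Navier--Stokes equations on $\T^d$ with dissipation $|\nabla|^\sigma$, $\sigma>1$, and with a power-law noise for which $Z$ has regularity $r>0$. We show that the law before blow-up is equivalent to $\mu$ if
\[
\sigma>\tfrac d2+(1-r)_+,
\]
and singular otherwise. Equivalence was proved in \cite{CHT} for $d=2$ when $\sigma=2$, and when $\frac43<\sigma<2$ and $r>2-\frac\sigma2$. Earlier, \cite{MS} treated $d=2$ and $\sigma>2$. As a second application, $\Phi^4_3$-measures with different coupling constants are mutually singular, and each is singular with respect to every Gaussian measure. Singularity was known with respect to the free field \cite{Hai17,BG,HKN} and with respect to smooth translates of the measure itself \cite{FP}.

Several ideas in the proofs come from earlier work. The use of Girsanov's theorem for a single time marginal goes back to \cite{MS,MRS}, and the comparison with a modified equation preserving $\mu$ is taken from \cite{CHT}. We construct such an equation whenever $\CK<\infty$. We compare it with \eqref{e:SPDE} by controlling low modes, as in asymptotic coupling \cite{Hai02}, but the number of controlled modes diverges in finite time, as in \cite{LR}. Singularity at almost every time was deduced from the time evolution of a statistic in \cite{CT,NT}, for deterministic equations. Our argument is related in spirit, but it rests on the Markov property and on the Carbery--Wright inequality \cite{CW}. The statistic used for Theorem~\ref{thm:B} is a frequency-localised version of the one in \cite{Hai17,HKN}.

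Section~\ref{sec:not} fixes the notation. Section~\ref{sec:main} states the two theorems and derives them from several lemmas. Section~\ref{sec:app} contains the applications, and the lemmas are proved in Section~\ref{sec:lem}. The appendices collect standard estimates.

\section{Notations}\label{sec:not}

\begin{itemize}[leftmargin=*]
\item We write $a\lesssim b$ for an inequality up to a constant, and $a\simeq b$ if it holds in both directions. The notation $O(N^{-\infty})$ means $O(N^{-C})$ for every $C$. The exponent $\kappa>0$ is small and may change from line to line.
\item The torus $\T^d=(\R/2\pi\Z)^d$ has volume one. We set $e_l(x)=e^{il\cdot x}$, $\hat f(l)=\int fe_{-l}$, $a(D)e_l=a(l)e_l$ and $\scal\xi=(1+|\xi|^2)^{1/2}$.
\item A \emph{symbol of order $n$} is a smooth function $a$ on $\R^d$ with $a(-\xi)=\overline{a(\xi)}$ that has a classical expansion. This means that there are degrees $n=n^{(0)}>n^{(1)}>\cdots\to-\infty$ and functions $a^{(j)}$, smooth away from $0$ and positively homogeneous of degree $n^{(j)}$, such that for all $J$ and $\alpha$
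\[
\Bigl|\partial^\alpha\Bigl(a-\sum_{j<J}a^{(j)}\Bigr)(\xi)\Bigr|\lesssim|\xi|^{n^{(J)}-|\alpha|},\qquad|\xi|\ge1.
\]
Any $a^{(j)}$ may vanish. We call $a^{(0)}$ the principal part. The symbol is \emph{elliptic} if it is positive and $a\simeq\scal\xi^n$. Products of symbols and real powers of elliptic symbols are symbols.
\item The letters $L,M,N$ denote powers of two. Fix a smooth radial $\chi\colon\R^d\to[0,1]$ equal to $1$ on $\{|\xi|\le1\}$ and to $0$ on $\{|\xi|\ge2\}$. Put $\chi_K=\chi(D/K)$ for $K>0$. The Littlewood--Paley blocks $\Delta_M=\varphi_M(D)$ are $\Delta_1=\chi_1$ and $\Delta_M=\chi_M-\chi_{M/2}$.
\item The space $\CC^\alpha$ is the completion of the smooth functions under $\|f\|_\alpha=\sup_MM^\alpha\|\Delta_Mf\|_{L^\infty}$. The paraproduct is $g\prec f=\sum_{M\ge8}\chi_{M/8}g\,\Delta_Mf$.
\item We set $\Gamma_k=\{l\in(\Z^d)^{k+1}:l_0+\dots+l_k=0\}$ and call $0,\dots,k$ the \emph{legs}. For a function on $\Gamma_k$ with values in $(k+1)$-tensors, $\Sym$ is the average over all permutations of the legs. A permutation acts on the frequencies and the tensor indices together.
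\end{itemize}

\section{Main results and their proofs}\label{sec:main}

\subsection{Setting and statements}

The unknown $u$ takes values in a finite-dimensional Euclidean space. The noise $\eta$ is white on $\R\times\T^d$ with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions. The symbols $\lambda$ and $q$ are scalar and elliptic. The measure $\mu$ has covariance $c(D)$, where
\[
c=\frac{q^2}{2\lambda}\simeq\scal\xi^{-d-2r}.
\]
This defines $r\in\R$, and $Z$ is continuous in $\CC^{r-\kappa}$. The nonlinearity is a finite sum of monomials
\begin{equation}\label{e:mon}
a_0(D)\,\Wick{\prod_{i=1}^ka_i(D)u},\qquad k\ge1,
\end{equation}
where $a_i$ is a symbol of order $n_i$. For systems, $a_0$ is a column and $a_1,\dots,a_k$ are rows. Wick products always refer to $\mu$. The truncation $F^L$ is obtained by replacing each $a_i(D)$, $0\le i\le k$, by $\chi_La_i(D)$.

For a monomial, set $r_i=r-n_i$ and, with $S$ ranging over subsets of $\{1,\dots,k\}$,
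\begin{equation}\label{e:exp}
A=\min_{|S|\ge1}\sum_{i\in S}r_i,\qquad B=\min_{|S|\ge2}\sum_{i\in S}r_i,\qquad\theta=A-n_0+\sigma-r.
\end{equation}
If $k=1$ then $B=\infty$. Let $\theta_*$ and $B_*$ be the smallest values of $\theta$ and $B$ among the monomials of $F$.

\begin{assum}\label{ass:DPD}
One has $\theta_*>0$ and $B_*>-\min(\theta_*,d/2)$.
\end{assum}

The first condition is subcriticality. The second is automatic when all products are classically defined. Fix exponents with $\max(0,-B_*)<\beta<\vartheta<\min(\theta_*,d/2)$ and $\gamma_0=(\vartheta-\beta)/\sigma<1$, and put
\[
X=\CC^{r+\beta}\subset X'=\CC^{r-\sigma+\vartheta},\qquad\CE=\CC^{r-1}.
\]

\begin{lemm}\label{lem:loc}
Under Assumption~\ref{ass:DPD}, the maps $\CN^L_t(v)=F^L(Z(t)+v)$ converge almost surely to a continuous map $\CN\colon\R\times X\to X'$. There are $C,\kappa>0$ and a continuous, stationary, adapted process $R_t\ge1+\|Z(t)\|_\CE$ with the following properties. All moments of $\sup_{[0,1]}R_t$ are finite. On the ball of radius $b\ge1$ in $X$, the supremum and Lipschitz norms of $\CN^L_t$, and the supremum norm of $L^\kappa(\CN^L_t-\CN_t)$, are at most $R_tb^C$.
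\end{lemm}

A \emph{solution starting at $t_0$} is an adapted process $u=Z+v$, with a stopping time $\zeta>t_0$, such that:
\begin{itemize}
\item $v\in C((t_0,\zeta),X)$ solves $\CL v+\CN(v)=0$ in the mild sense on compact subintervals;
\item $\|v(t)\|_X\to\infty$ as $t\uparrow\zeta$ if $\zeta<\infty$.
\end{itemize}
Nothing is required as $t\downarrow t_0$, so the initial condition is unrestricted. Since $\|e^{-t\lambda(D)}\|_{X'\to X}\lesssim t^{\gamma_0-1}$, Picard iteration gives a unique solution for each $\mathcal F_{t_0}$-measurable $v(t_0)\in X$. The solution with $v(t_0)=0$ is called \emph{canonical}. Unless stated otherwise, $t_0=0$. We write
\[
\Law_t(u)=\P(u(t)\in\cdot\,,\ t<\zeta).
\]

For $l\in\Gamma_k$, let $f_k(l)$ be the sum of $a_0(-l_0)\otimes a_1(l_1)\otimes\dots\otimes a_k(l_k)$ over the monomials of degree $k$, averaged over the permutations of the legs $1,\dots,k$. Define
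\begin{equation}\label{e:K}
V_k=\Sym\Bigl[\frac{f_k(l)}{c(l_0)}\Bigr],\qquad
\CK=\sum_k\sum_{l\in\Gamma_k}\frac{|V_k(l)|^2\,c(l_0)\cdots c(l_k)}{(\lambda(l_0)+\dots+\lambda(l_k))^2}.
\end{equation}

\begin{thm}\label{thm:A}
Let Assumption~\ref{ass:DPD} hold, let $u$ be any solution of \eqref{e:SPDE}, and let $T>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\CK<\infty$, then $\Law_T(u)$ and $\mu$ are equivalent.
\item If $\CK=\infty$, then $\Law_T(u)$ and $\mu$ are mutually singular.
\end{enumerate}
\end{thm}

For the second theorem we replace Assumption~\ref{ass:DPD} by the following.

\begin{assum}\label{ass:sub}
The equation is scalar, and $F$ is a single monomial with $r_i\le0$ for $1\le i\le k$, $A>-(d+\sigma)/2$ and $\theta>0$.
\end{assum}

\begin{lemm}\label{lem:Y}
Under Assumption~\ref{ass:sub}, the stationary solutions of $\CL Y^L=F^L(Z)$ converge to a process $Y$ in the $k$th Wiener chaos, and
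\begin{equation}\label{e:Y}
\E|\hat Y(t,p)|^2\lesssim\scal p^{-d-2(r+\theta)+\kappa}.
\end{equation}
For all $\kappa>0$ and all $\gamma>\frac12$ close enough to $\frac12$, the process $Y$ is continuous in $\CC^{r+\theta-\kappa}$ and locally $\gamma$-H\"older continuous in $\CC^{r+\theta-\sigma\gamma-\kappa}$.
\end{lemm}

Let $V^\circ$ be obtained from $V_k$ by replacing $a_0,\dots,a_k$ and $c$ by their principal parts. It is a homogeneous function of nonzero vectors $\xi_0,\dots,\xi_k\in\R^d$ with sum zero.

\begin{thm}\label{thm:B}
Let Assumption~\ref{ass:sub} hold and let $T>0$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $\theta\le d/2$ and $V^\circ\not\equiv0$. There are polynomial maps $\CT_J$, depending only on $\lambda$, $q$ and $F$, with the following property. Let $u,g,v$ be random distributions such that, for some $\eps>0$, almost surely
\begin{equation}\label{e:ansatz}
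u=Z(T)-g\prec Y(T)+v,\qquad g\in\CC^\eps,\quad v\in\CC^{r+\theta+\eps}.
\end{equation}
Then, almost surely, each Fourier coefficient of $\CT_J(u)$ converges to that of $g$ as $J\to\infty$. In particular, the law of $u$ is singular with respect to $\mu$ if $g\not\equiv0$ almost surely, and different deterministic $g$ give mutually singular laws.
\item If in addition $k\ge2$ and $g$ is a nonzero deterministic constant, then the law of $u$ is singular with respect to every Gaussian measure on the space of distributions.
\item Suppose that $\theta>d/2$. Let $u=Z-Y+v$, where $v$ is adapted and belongs almost surely to $C([s,T],\CC^{r+\Theta})\cap C^\gamma([s,T],\CC^{r+\Theta-\sigma\gamma})$ for some $s<T$, $\Theta>d/2$ and $\gamma>\frac12$. Then the law of $u(T)$ is absolutely continuous with respect to $\mu$.
\end{enumerate}
\end{thm}

\begin{rem}
In \cite{HKN} one has $\lambda=\scal\xi^\sigma$, $q=\scal\xi^m$ and $a_i=\scal\xi^{n_i}$. Hence $r=\frac{\sigma-d}2-m$ and $V^\circ>0$. Assumptions 3.2 and 3.3 there imply our Assumption~\ref{ass:sub}. Assumption 3.5 there is \eqref{e:ansatz} with $g=1$, since $1\prec Y-Y$ is smooth. The condition $A+\frac\sigma2\le n_0-m$ reads $\theta\le d/2$. Thus (i) contains \cite[Theorem~3.9]{HKN}. This includes the case $\sigma=0$ allowed there, since the proofs of \eqref{e:Y} and (i) do not use $\sigma>0$.
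\end{rem}

\subsection{Proof of the dichotomy}

Assumption~\ref{ass:DPD} is in force throughout this subsection. For a polynomial $\Phi$ in finitely many Fourier modes, let $\nabla_{F^L}\Phi$ be its derivative in the direction $F^L$. Gaussian integration by parts gives $\int\nabla_{F^L}\Phi\,d\mu=\int\Phi\Div_\mu F^L\,d\mu$, where
\begin{equation}\label{e:div}
\Div_\mu F^L=\sum_k\sum_{l\in\Gamma_k}V_k(l)\,\Wick{\hat u(l_0)\cdots\hat u(l_k)}\prod_{j=0}^k\chi(l_j/L).
\end{equation}
Tensor indices are contracted here. For $L\ge N$, let $Q_N$ be the part of this sum with all $|l_j|\le N$. It does not depend on $L$ and is orthogonal in $L^2(\mu)$ to the rest of the sum. Put $\dd_N=\|Q_N\|_{L^2(\mu)}$. Then
\begin{equation}\label{e:dN}
\dd_N^2\simeq\sum_k\sum_{l\in\Gamma_k,\ \max|l_j|\le N}|V_k(l)|^2\prod_jc(l_j),\qquad\CK\simeq\sum_NN^{-2\sigma}\dd_N^2.
\end{equation}

We use four lemmas. The first shows that there is no borderline behaviour.

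\begin{lemm}\label{lem:gap}
If $\CK<\infty$, then $\dd_N\lesssim N^{\sigma-\eps}$ for some $\eps>0$. If $\CK=\infty$, then $\dd_N\gtrsim N^\sigma$ for all large $N$.
\end{lemm}

The second removes the divergence of $F$ by a regular correction.

\begin{lemm}\label{lem:G}
If $\CK<\infty$, there are $\Theta>d/2$, $\kappa>0$ and bounded polynomial maps $G,G^L\colon\CC^{r-\kappa}\to\CC^{r-\sigma+\Theta}$ with the following properties. The map $G^L$ involves only the modes $|l|\le2L$, the multilinear coefficients of $G^L-G$ have norm $O(L^{-\kappa})$, and $\Div_\mu(F^L-G^L)=0$.
\end{lemm}

If $\CK=\infty$ we set $G=G^L=0$. After enlarging $R_t$, Lemma~\ref{lem:loc} also holds for $F-G$, so solutions with this nonlinearity are defined as before.

\begin{lemm}\label{lem:couple}
Let $u_1,u_2$ be solutions starting at times $t_1\le t_2$, each with nonlinearity $F$ or $F-G$. Then $\Law_T(u_1)\ll\Law_T(u_2)$ for every $T>t_2$.
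\end{lemm}

\begin{lemm}\label{lem:gen}
For polynomials $\Phi$ of bounded degree in the modes $|l|\le N$, uniformly in $L\ge N$,
\[
\|\CG_0\Phi-\nabla_{F^L}\Phi\|_{L^2(\mu)}\lesssim(N^\sigma+\dd_N)\|\Phi\|_{L^2(\mu)}.
\]
\end{lemm}

We also record two consequences of Lemma~\ref{lem:loc}, valid for both nonlinearities.

\emph{The Markov property.} For $x\in\CE$, let $Z^x$ and $u^{x,L}$ solve the linear and the truncated equation with initial condition $x$. Both are defined pathwise, mode by mode. Set $\CS_t(x,\eta)=\lim_Lu^{x,L}(t)$ if $u^{x,L}-Z^x$ exists on $[0,t]$ for large $L$ and converges in $C([0,t],X)$. Otherwise let $\CS_t(x,\eta)$ be a cemetery state $\dagger$. This map is measurable. Let $P_t(x,\cdot)$ be the restriction of its law to $\CE$.

By Lemma~\ref{lem:loc} and Gronwall's lemma, the solutions of $\CL v^L+\CN^L(v^L)=h$ with a fixed initial value in $X$ converge on a compact interval exactly when the solution of $\CL v+\CN(v)=h$ exists there. In that case they converge to it. This is a pathwise statement, valid for every $h$ bounded in $X'$. Taking $h=0$ and setting $u=\dagger$ from time $\zeta$ on, we get
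\begin{equation}\label{e:Markov}
u(s+t)=\CS_t(u(s),\eta(s+\cdot))\ \text{ on }\{s<\zeta\},\qquad\Law_{s+t}(u)=\Law_s(u)P_t.
\end{equation}
This holds for $s>t_0$, and also for $s=t_0$ if $u$ is canonical.

\emph{Short times.} For small $\tau$ put $\tau'=\inf\{t\ge0:R_t\ge\tau^{-\gamma_0/2}\}$. The Picard map of the canonical solution is a contraction of the unit ball of $C([0,\tau\wedge\tau'],X)$, with ratio $O(\tau^{\gamma_0/2})$. Hence, for every $C$,
\begin{equation}\label{e:short}
\P(\zeta\le\tau)\le\P(\tau'\le\tau)=O(\tau^C).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}\,(i)]
Let $\tilde u$ be the canonical solution with nonlinearity $F-G$, and let $\zeta$ be its lifetime. The truncated equation consists of a finite-dimensional elliptic diffusion and independent Ornstein--Uhlenbeck modes. Since $\Div_\mu(F^L-G^L)=0$, the Gaussian density solves the stationary Fokker--Planck equation of this diffusion. By the maximum principle, the truncated process, started from $\mu$ and killed when the diffusion leaves a ball, has law at most $\mu$ at all times. We let the ball grow and then let $L\to\infty$. Fatou's lemma for nonnegative continuous test functions gives $\Law_t(\tilde u)\le\mu$.

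We now use Bourgain's argument \cite{Bou}. By \eqref{e:Markov}, $\P(j\tau<\zeta\le(j+1)\tau)\le\P(\zeta\le\tau)$ for all $j\ge0$. Summing over $j\le T/\tau$ and using \eqref{e:short} as $\tau\to0$, we find $\zeta>T$ almost surely. Thus $\Law_T(\tilde u)=\mu$. Lemma~\ref{lem:couple}, applied to $u$ and $\tilde u$ in both orders, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}\,(ii)]
In this proof $u$ denotes the canonical solution, and we set $\nu=\int_0^\infty e^{-t}\Law_t(u)\,dt$. Let $u'$ be any solution. Apply Lemma~\ref{lem:couple} to $u'$ and the canonical solution starting at $T-t$. By stationarity, $\Law_T(u')\ll\Law_t(u)$ for all $t\in(0,T]$, so $\Law_T(u')\ll\nu$. It therefore suffices to prove that $\nu\perp\mu$.

Suppose that this fails. Then there is a Borel set $E_0\subset\CE$ with $\mu(E_0)>0$ and $\mu|_{E_0}\le C\nu$. Fix any Borel set $E\subset E_0$.

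\emph{Step 1: continuity in total variation.} We claim that
\begin{equation}\label{e:TV}
\bigl\|\mu|_EP_t-\mu|_E\bigr\|_{\rm TV}\to0\qquad\text{as }t\to0.
\end{equation}
By \eqref{e:Markov} we have $\nu P_t\le e^t\nu$, so $P_t$ has norm at most $e^{t/2}$ on $L^2(\nu)$. Write $\mu|_E=\phi\nu$ with $\phi$ bounded. Then $\mu|_EP_t=(P_t^*\phi)\nu$, and this measure is the law of $u(t)$ on $\{Z(0)\in E,\ t<\zeta\}$. It converges weakly to $\mu|_E$, because $u$ is continuous at $0$. Bounded continuous functions are dense in $L^2(\nu)$, so $P_t^*\phi\to\phi$ weakly in $L^2(\nu)$. The bound $\|P_t^*\phi\|\le e^{t/2}\|\phi\|$ makes the convergence strong, and \eqref{e:TV} follows.

\emph{Step 2: polynomial observables.} Put $\tau=N^{-\sigma}$ and $\Omega_N=\{\tau<\tau'\}$, so that $\P(\Omega_N^c)=O(N^{-\infty})$. Call a sequence $(\Psi_N)$ \emph{tame} if it is bounded in $L^2(\mu)$ and consists of polynomials of bounded degree in the modes $|l|\le N^C$, for some $C$. We claim that every tame sequence satisfies
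\begin{equation}\label{e:tame}
\sup_{t\le\tau}\Bigl|\E\bigl[\one_E(Z(0))\one_{\Omega_N}\Psi_N(u(t))\bigr]-\int_E\Psi_N\,d\mu\Bigr|\to0.
\end{equation}

An expansion in Hermite polynomials bounds $\Psi_N$ and its derivative by $N^{C'}(1+\|\cdot\|_\CE)^{C'}$. Let $U=Z+v^j$, where $v^j$ is the $j$th Picard iterate starting from $v^0=0$. On $\Omega_N$ we have $\|u(t)-U(t)\|_X\lesssim\tau^{j\gamma_0/2}$ for $t\le\tau$. We can therefore fix $j$, independently of $N$, such that for large $N$
\[
|\Psi_N(u(t))-\Psi_N(U(t))|\le1\qquad\text{on }\Omega_N,\quad t\le\tau.
\]
Now use \eqref{e:TV} for $E_0$ and Chebyshev's inequality under $\mu$. They give a constant $C''$ with
\[
\P\bigl(|\Psi_N(U(t))|\le C''\bigr)\ge\tfrac12\mu(E_0)
\]
for all large $N$ and $t\le\tau$. The variables $\Psi_N(U(t))$ lie in a fixed finite sum of Wiener chaoses. By \eqref{e:CW} they are bounded in $L^2(\P)$, and hence so are the variables $\one_{\Omega_N}\Psi_N(u(t))$.

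The expression in \eqref{e:tame} compares the integrals of $\Psi_N$ against two measures. The second moments of $\Psi_N$ under both are bounded, and their total variation distance tends to zero by \eqref{e:TV}. The Cauchy--Schwarz inequality proves \eqref{e:tame}.

\emph{Step 3: It\^o's formula.} Let $\Phi_N=Q_N/\dd_N$ and $L=N^p$, with $p$ a large integer. By Lemma~\ref{lem:loc}, replacing $\CN$ by $\CN^L$ changes the drift of $\Phi_N(u(t))$ by at most $1$ for $t<\tau\wedge\tau'$ and large $N$. Put
\[
\Psi_N=\dd_N^{-1}\bigl(\CG_0\Phi_N-\nabla_{F^L}\Phi_N\bigr).
\]
By Lemmas~\ref{lem:gap} and~\ref{lem:gen}, both $(\Phi_N)$ and $(\Psi_N)$ are tame. By \eqref{e:div}, $\int\Psi_N\,d\mu=-1$.

Apply It\^o's formula to $\Phi_N(u)$ on $[0,\tau\wedge\tau']$, multiply by $\one_E(Z(0))$ and take expectations. The martingale term has mean zero. The other terms have $L^2$-norms bounded by a power of $N$, so $\Omega_N^c$ contributes $O(N^{-\infty})$. Applying \eqref{e:tame} to $\Phi_N$ on the left and to $\Psi_N$ on the right gives
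\[
o(1)=\tau\dd_N\Bigl(\int_E\Psi_N\,d\mu+o(1)\Bigr).
\]
Since $\tau\dd_N\gtrsim1$, it follows that $\int_E\Psi_N\,d\mu\to0$ for every $E\subset E_0$.

Let $\Psi$ be a weak limit point of $(\Psi_N)$ in $L^2(\mu)$. It lies in a finite sum of Wiener chaoses, has mean $-1$, and vanishes almost everywhere on $E_0$. This contradicts \eqref{e:CW}.
\end{proof}

\subsection{Proof of the second theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}\,(i)]
We may assume that $\eps<\min(\theta,1)$. Choose $\xi$ with $V^\circ(\xi)\ne0$. If $k\ge2$, perturb $\xi$ so that also $\xi_i+\xi_j\ne0$ for $i\ne j$. Let $\psi_j\ge0$ be a smooth bump function which is positive at $-\xi_j$ and supported in a sufficiently small ball around that point. Define
\begin{gather*}
\Xi_N(\phi)=\prod_{j=0}^kN^r\psi_j(D/N)\phi,\qquad Z_j=N^r\psi_j(D/N)Z(T),\\
Y_j=N^{r+\theta}\psi_j(D/N)Y(T),\qquad W_N=\sum_{j=0}^kY_j\prod_{i\ne j}Z_i.
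\end{gather*}
Almost surely, $Z_j$ and $Y_j$ are $O(N^\kappa)$ in $L^\infty$ for every $\kappa>0$. By \eqref{e:ansatz} and \eqref{e:comm},
\[
N^r\psi_j(D/N)u=Z_j-N^{-\theta}gY_j+O(N^{-\theta-\eps+\kappa}).
\]
Multiplying these identities gives, almost surely in $L^\infty$,
\begin{equation}\label{e:expand}
N^\theta\Xi_N(u)=N^\theta\Xi_N(Z(T))-gW_N+o(1).
\end{equation}

\emph{The mean of $W_N$.} Wick's theorem and an integration in time give, for $l\in\Gamma_k$,
\[
\E\Bigl[\hat Y(T,-l_0)\prod_{i=1}^k\hat Z(T,-l_i)\Bigr]=\frac{k!\,f_k(l)\prod_{i\ge1}c(l_i)}{\sum_{j\ge0}\lambda(l_j)}.
\]
The sum over the position of $Y$ in $W_N$ symmetrises this expression:
\[
\E W_N=(k+1)!\,N^{\theta+(k+1)r}\sum_{l\in\Gamma_k}\frac{V_k(l)}{\sum_j\lambda(l_j)}\prod_{j=0}^kc(l_j)\psi_j(-l_j/N).
\]
Since $A=kr-\sum_{i\ge1}n_i$, the function $V_k\prod c/\sum\lambda$ has order $-\theta-(k+1)r-kd$. Up to an error $o(1)$, the right-hand side is thus a Riemann sum for the corresponding integral of principal parts. Hence $\E W_N\to m_0$, and $m_0\ne0$ if the balls are small.

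\emph{The fluctuations.} The coefficients $\hat Z_i(l)$ are orthogonal and have variance $O(N^{-d})$. By \eqref{e:wick} and Parseval's identity, every random field $W$ in a fixed finite sum of chaoses satisfies
\begin{equation}\label{e:fluct}
\E\Bigl|\int e_{-p}\,Z_i\diamond W\Bigr|^2\lesssim N^{-d}\,\E\|W\|_{L^2}^2,\qquad p\in\Z^d.
\end{equation}
If $k\ge2$, our choice of supports gives $\E[Z_i(x)Z_j(x)]=0$ for $i\ne j$. For every $k\ge1$ we therefore have
\[
\Xi_N(Z(T))-\E\,\Xi_N(Z(T))=Z_0\diamond(Z_1\cdots Z_k).
\]
Next, apply $Z_iW=Z_i\diamond W+\mathrm D_{Z_i}W$ successively to the $k$ factors $Z_i$ in a term of $W_N$. Each derivative falls on $Y_j$, and $k$ derivatives of $Y_j$ give a constant. Hence $W_N-\E W_N$ is a finite sum of terms $Z_i\diamond W$, with $\E\|W\|^2_{L^2}\lesssim N^\kappa$ by \eqref{e:Y} and hypercontractivity. Its frequencies are $O(N)$, so \eqref{e:fluct} gives
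\[
\E\|W_N-\E W_N\|_{H^{-\eps/2}}^2\lesssim N^{\kappa-\eps}.
\]
By the Borel--Cantelli lemma, $W_N\to m_0$ almost surely in $H^{-\eps/2}$. Since $ge_{-p}\in H^{\eps/2}$, the Fourier coefficients of $gW_N$ converge to those of $m_0g$.

Finally, let $N_j=b^j$ with $b$ a large power of two, and set
\[
\CT_J(\phi)=-\frac1{m_0J}\sum_{j=1}^JN_j^\theta\Bigl(\Xi_{N_j}(\phi)-\int\Xi_{N_j}\,d\mu\Bigr).
\]
For $\phi=Z(T)$ the summands are centred. They are independent, since they involve disjoint annuli of frequencies. By \eqref{e:fluct}, their Fourier coefficients have variance $O(N_j^{2\theta-d})=O(1)$. By the strong law of large numbers, each Fourier coefficient of $\CT_J(Z(T))$ tends to $0$. The claim now follows from \eqref{e:expand}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}\,(ii)]
Let $E_a=\{\phi:\int_{\T^d}\CT_J(\phi)\to a\}$, and let $\gamma$ be a Gaussian measure. If $\gamma(E_a)>0$, then \eqref{e:CW} shows that $\int_{\T^d}\CT_J\to a$ in $L^2(\gamma)$. Thus $\gamma$ charges at most one of the sets $E_a$.

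Put $\alpha=(\frac23,\frac23,-\frac13)$ and $H(\phi_1,\phi_2,\phi_3)=\sum\alpha_i\phi_i$. Since $\sum\alpha_i=\sum\alpha_i^2=1$, the map $H$ sends $\gamma^{\otimes3}$ to $\gamma$. Take three independent copies $(u^i,Z^i,Y^i)$ of $(u,Z(T),Y(T))$. Then $H(u^1,u^2,u^3)$ has the form \eqref{e:ansatz}, with $\sum\alpha_iZ^i$ and $\sum\alpha_iY^i$ in place of $Z(T)$ and $Y(T)$. The first field has law $\mu$. The second lies in the $k$th chaos and satisfies \eqref{e:Y}.

The proof of (i) applies to this pair with one change. All $k$ Gaussian factors paired with $Y^i$ must come from the $i$th copy, so $\E W_N$ is multiplied by $\bar\alpha=\sum\alpha_i^{k+1}\le\frac23$. Hence $H(u^1,u^2,u^3)\in E_{\bar\alpha g}$ almost surely.

Suppose that a nonzero measure $\pi$ is dominated by both $\gamma$ and the law of $u$. Then $\gamma(E_g)\ge\pi(E_g)>0$ and $\gamma(E_{\bar\alpha g})\ge\pi^{\otimes3}(H^{-1}E_{\bar\alpha g})>0$. This is impossible, since $\bar\alpha g\ne g$.
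\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}\,(iii)]
This is a variant of the time-shifted Girsanov method of \cite{MS,MRS}. By interpolation we may decrease $\gamma$, and then $\Theta$. By Lemma~\ref{lem:Y} we may thus assume that $w=v-Y$ has the regularity required of $v$, that $\gamma<1$, and that $\Theta-\frac d2<\sigma(\gamma-\frac12)$. Let $\phi$ be smooth, equal to $0$ up to time $(s+T)/2$ and equal to $1$ near $T$. Define the adapted processes
\[
\bar w_t=\frac1{T-t}\int_{2t-T}^tw_{t'}\,dt',\qquad H_t=\phi(t)\chi_{K(t)}\bar w_t,\qquad h=\CL H,
\]
where $K(t)=(T-t)^{-1/\sigma}$. Then $H_t\to w_T$ as $t\to T$. The process $\bar w$ is bounded in $\CC^{r+\Theta}$, and
\[
\partial_t\bar w_t=\frac{\bar w_t+w_t-2w_{2t-T}}{T-t}=O(K^{\sigma(1-\gamma)})\quad\text{in }\CC^{r+\Theta-\sigma\gamma}.
\]
The operator $\partial_t\chi_K$ has size $K^\sigma$ and acts on frequencies of size $K$. The symbol $1/q$ has order $r+\frac{d-\sigma}2$. Summing over the blocks $M\lesssim K$ gives, with a random constant,
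\begin{equation}\label{e:cost}
\|q(D)^{-1}h_t\|_{L^2}^2\lesssim K(t)^{d+\sigma-2\Theta}\simeq(T-t)^{-1+(2\Theta-d)/\sigma}.
\end{equation}
This is integrable. Now $u(T)$ is the value at $T$ of the linear solution driven by $\eta+q(D)^{-1}h$. Stop $h$ when the integral of the left-hand side of \eqref{e:cost} reaches a level $R$, apply Girsanov's theorem, and let $R\to\infty$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Products of Bessel potentials}

The following result removes Assumptions 3.2 and 3.5 of \cite{HKN} in the range of Assumption~\ref{ass:DPD}, and adds the converse.

\begin{cor}
Let $F(u)=\scal\nabla^{n_0}\Wick{\prod_{i=1}^k\scal\nabla^{n_i}u}$ satisfy Assumption~\ref{ass:DPD}, and define $\theta$ by \eqref{e:exp}. For every solution and every $T>0$, $\Law_T(u)$ is singular with respect to $\mu$ if $\theta\le d/2$, and equivalent to $\mu$ if $\theta>d/2$.
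\end{cor}

\begin{proof}
All terms of $V_k$ are positive, so
\[
\dd_N^2\simeq\sum_{l\in\Gamma_k,\ \max|l_j|\le N}\scal{l_0}^{2(r+n_0)+d}\prod_{i\ge1}\scal{l_i}^{-d-2r_i}.
\]
By Lemma~\ref{lem:sum}, this is $\lesssim\sum_{M\le N}M^{2\sigma+d-2\theta+\kappa}$. Hence $\CK<\infty$ if $\theta>d/2$. Conversely, let $S$ attain the minimum defining $A$. Keep only the terms with $|l_j|\simeq N$ for $j\in S\cup\{0\}$ and $l_j=0$ otherwise. This gives $\dd_N^2\gtrsim N^{2\sigma+d-2\theta}$, so $\CK=\infty$ if $\theta\le d/2$.
\end{proof}

For example, take $F=\Wick{u^3}$, $\sigma=2$ and any $r>0$. Then $\theta=2$, and the law is singular exactly when $d\ge4$, however smooth the noise is.

\subsection{The Navier--Stokes equations}

Let $d\ge2$, $\sigma>1$ and $r>0$. Let $\Pi$ be the projection onto divergence-free fields of mean zero, and consider
\begin{equation}\label{e:NS}
\partial_tu+|\nabla|^\sigma u+\Pi\Div(u\otimes u)=\sqrt2\,|\nabla|^{\frac{\sigma-d}2-r}\Pi\eta,\qquad u=\Pi u.
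\end{equation}
Let $\mu_r$ be the centred Gaussian measure with covariance $|\nabla|^{-d-2r}\Pi$.

\begin{cor}\label{cor:NS}
For every solution of \eqref{e:NS} and every $T>0$, $\Law_T(u)$ is equivalent to $\mu_r$ if $\sigma>\frac d2+(1-r)_+$, and singular with respect to $\mu_r$ otherwise.
\end{cor}

\begin{proof}
After modification on $\{|\xi|<1\}$, the multipliers are symbols. Take $F(u)=\Pi\Div(\Pi u\otimes\Pi u)$, and let $(1-\Pi)u$ be the stationary linear solution driven by $(1-\Pi)\eta$, chosen independent of $\Pi u$. This turns \eqref{e:NS} into \eqref{e:SPDE} and multiplies both measures by the same independent factor. Wick ordering has no effect, since the divergence kills constants. Assumption~\ref{ass:DPD} holds with $\theta_*=\sigma-1$ and $B_*=2r$.

Put $s_j=|l_j|^2$ and $w(s)=s^{d/2+r}$. On unit vectors $z_j\perp l_j$ we have
\[
V_2(l)[z_0,z_1,z_2]=\frac i6\sum_{(a,b,c)}\bigl(w(s_a)-w(s_c)\bigr)(z_b\cdot l_c)(z_a\cdot z_c),
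\]
where the sum is over cyclic permutations of $(0,1,2)$. Suppose that $|l_0|\simeq M\lesssim N\simeq|l_1|\simeq|l_2|$. If $b=0$, the first factor is $O(MN^{d+2r-1})$. If $b\ne0$, then $|z_b\cdot l_c|=|z_b\cdot l_0|\lesssim M$. Hence $|V_2|\lesssim MN^{d+2r}$.

For the lower bound, let $z_j$ be $l_j/|l_j|$ rotated by a right angle in the plane of the three frequencies. Since $l_a\cdot l_c=s_b-\frac12(s_0+s_1+s_2)$, we obtain
\[
|V_2(l)[z_0,z_1,z_2]|=\frac{|l_0\wedge l_1|}{6|l_0||l_1||l_2|}\,\bigl|(s_0-s_1)(s_1-s_2)(s_2-s_0)\bigr|\,w[s_0,s_1,s_2].
\]
The last factor is a second divided difference, that is, an average of $\frac12w''$ over a simplex. As $d/2+r>1$, it is $\gtrsim N^{d+2r-4}$. Suppose that $M/N$ is small and that the angle between $l_0$ and $l_1$ lies in $[\frac\pi4,\frac\pi3]$. Then $s_2-s_1\simeq MN$, so $|V_2|\gtrsim MN^{d+2r}$. There are $\simeq M^dN^d$ such triples. Therefore
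\[
\dd_N^2\simeq N^d\sum_{M\le N}M^{2-2r}
\]
for large $N$. The claim follows from \eqref{e:dN} and Theorem~\ref{thm:A}.
\end{proof}

In the notation of \cite{CHT} one has $d=2$, $\sigma=2\gamma$ and $r=\alpha$. For every $\gamma\in(\frac12,1]$ and $\alpha>0$, equivalence thus holds exactly when $\alpha>2-2\gamma$. Absolute continuity in this range of $\alpha$ was expected there for $\gamma>\frac23$. For the ordinary Laplacian, equivalence holds in dimension three exactly when $r>\frac12$, and it never holds for $d\ge4$.

\subsection{The \texorpdfstring{$\Phi^4_3$}{Phi43}-model and the Burgers equation}

\begin{cor}
Let $u_g$ solve the renormalised equation $\partial_tu+(1-\Delta)u+gu^3=\sqrt2\eta$ on $\T^3$, with $g>0$, and let $T>0$. The laws of $u_g(T)$ for different $g$ are mutually singular, and each is singular with respect to every Gaussian measure. The same holds for the $\Phi^4_3$-measures.
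\end{cor}

\begin{proof}
Here $r=-\frac12$, $A=-\frac32$, $\theta=1$ and $V^\circ>0$. The solutions are global, and $u_g(T)-Z(T)+gY(T)\in\CC^{1-\kappa}$; see \cite{Hai14,MW} and \cite[Section~4.1]{HKN}. Apply Theorem~\ref{thm:B}\,(i) and (ii). For the last claim, take stationary solutions.
\end{proof}

For the Burgers nonlinearity $\partial_x(u^2)$ with $d=1$ and $\sigma=2$, the function $V^\circ$ is a multiple of $\sum_j\xi_j|\xi_j|^{1+2r}$. Evaluation at $(1,1,-2)$ shows that it vanishes identically only for $r=-\frac12$. For $-\frac34<r<-\frac12$, Assumption~\ref{ass:sub} holds and $\theta=1+r<\frac12$. In this range, every solution with the expansion \eqref{e:ansatz} and $g=1$ therefore has a singular law, although the constant used in \cite[Theorem~3.16]{HKN} vanishes. This complements the absolute continuity proved for $r>-\frac12$ in \cite{MRS}.

\section{Proofs of lemmas}\label{sec:lem}

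\begin{proof}[Proof of Lemma~\ref{lem:loc}]
It suffices to treat one monomial. For $S\subset\{1,\dots,k\}$ put $Z^L_S=\Wick{\prod_{i\in S}\chi_La_i(D)Z}$. Then
\begin{equation}\label{e:binom}
\CN^L(v)=\chi_La_0(D)\sum_SZ^L_S\prod_{i\notin S}\chi_La_i(D)v.
\end{equation}
For $S\ne\emptyset$, let $A_S\ge A$ be defined as in \eqref{e:exp}, using only subsets of $S$. Wick's theorem and Lemma~\ref{lem:sum} give
\[
\E|\hat Z_S^L(t,p)|^2\lesssim\sum_{\sum_Sl_i=p}\ \prod_{i\in S}\scal{l_i}^{-d-2r_i}\lesssim\scal p^{-d-2A_S+2\kappa}.
\]
The last bound allows an extra factor $M^\kappa$ in the sum, where $M$ is the largest frequency. For $Z^{2L}_S-Z^L_S$ only $M\gtrsim L$ contributes, so we may insert the factor $(M/L)^{\kappa/2}$. For a time increment we may insert $(M^\sigma|t-s|)^{\kappa/(2\sigma)}$. Hypercontractivity, Besov embedding and Kolmogorov's criterion now show that $Z^L_S$ converges in $C([0,1],\CC^{A_S-2\kappa})$. The convergence holds in every $L^p(\P)$ at a rate $L^{-\kappa'}$, with $\kappa'>0$ independent of $p$.

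The factors in \eqref{e:binom} have regularities $A_S-2\kappa$ and $r_i+\beta$. Any two of these have a sum of at least $B+\beta-2\kappa>0$. By \eqref{e:prod}, their product is a bounded multilinear map into $\CC^{A-3\kappa}$. The operator $a_0(D)$ maps this space into $\CC^{r-\sigma+\theta-3\kappa}\subset X'$. All inequalities between exponents are strict, so we may also use $\|(1-\chi_L)f\|_{\alpha-\kappa}\lesssim L^{-\kappa}\|f\|_\alpha$ in each factor and in the output. The lemma follows with
\[
R_t=C\Bigl(1+\|Z(t)\|_\CE+\sum_{S\neq\emptyset}\Bigl(\|Z_S(t)\|+\sum_LL^{\kappa'/2}\|Z_S^L(t)-Z_S(t)\|\Bigr)\Bigr),
\]
where $Z_S=\lim_LZ_S^L$ and the unlabelled norms are those of $\CC^{A_S-2\kappa}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Y}]
Let $y$ be the stationary solution of $\dot y+ay=z$, where $z$ has covariance $e^{-b|t-s|}$. Then, for $\gamma\in[\frac12,1]$,
\[
\E|y_t|^2=\frac1{a(a+b)},\qquad\E|y_t-y_s|^2\lesssim\min\Bigl(|t-s|^2,\frac{|t-s|}b\Bigr)\le|t-s|^{2\gamma}b^{2\gamma-2}.
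\]
Apply this to the terms of the chaos expansion of $\hat Y^L(\cdot,p)$. There $a=\lambda(p)$ and $b=\sum_{i\ge1}\lambda(l_i)\simeq M^\sigma$, where $M\gtrsim\scal p$ is the dyadic size of the largest frequency. For fixed $p$ and $M$, the sum of $\prod_{i\ge1}\scal{l_i}^{-d-2r_i}$ is $O(M^{-d-2A+\kappa})$. Hence
\begin{align*}
\E|\hat Y^L(t,p)|^2&\lesssim\scal p^{2n_0-\sigma}\sum_{M\gtrsim\scal p}M^{-d-2A-\sigma+\kappa},\\
\E|\hat Y^L(t,p)-\hat Y^L(s,p)|^2&\lesssim|t-s|^{2\gamma}\scal p^{2n_0}\sum_{M\gtrsim\scal p}M^{-d-2A-(2-2\gamma)\sigma+\kappa}.
\end{align*}
Since $d+2A+\sigma>0$, both series converge for small $\kappa$ and $\gamma$ close to $\frac12$. Dominated convergence gives the limit $Y$ and \eqref{e:Y}. The bound on increments is the right-hand side of \eqref{e:Y} multiplied by $(\scal p^\sigma|t-s|)^{2\gamma}$. Interpolation, hypercontractivity and Kolmogorov's criterion give the path regularity.
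\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
By \eqref{e:dN}, it is enough to show that one of the two bounds on $\dd_N$ always holds. Fix $k$ and an entry $W$ of the tensor $V_k\prod_jc(l_j)^{1/2}$. It is a finite sum of products $\prod_jm_j(l_j)$ of symbols. Let $\Sigma=\{s\in[0,1]^{k+1}:\max_js_j=1\}$, and for $s\in\Sigma$ put
\[
\Gamma(s,\delta,N)=\{l\in\Gamma_k:N^{s_j-\delta}\le\scal{l_j}\le N^{s_j+\delta}\text{ for all }j\}.
\]
We claim that for each $s$, either $\dd_N\gtrsim N^\sigma$ for all large $N$, or there is $\delta>0$ with
\begin{equation}\label{e:local}
\sum_{l\in\Gamma(s,\delta,N)}|W(l)|^2\lesssim N^{2\sigma-\delta}.
\end{equation}
This suffices. Indeed, if \eqref{e:local} holds for every $s$, cover the compact set $\Sigma$ by finitely many open cubes with centres $s$ and radii $\delta(s)/2$. For large $N$, the corresponding sets $\Gamma(s,\delta(s),N)$ contain every $l$ with $N/2<\max_j\scal{l_j}\le N$. Summing over dyadic shells, entries and degrees gives $\dd_N\lesssim N^{\sigma-\eps}$.

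To prove the claim, relabel the legs so that $s_0=1$. Put $I=\{j\ge1:s_j=1\}$ and $J=\{j:s_j=0\}$. If $I$ is empty, then $\Gamma(s,\delta,N)$ is empty for small $\delta$ and large $N$. Otherwise write
\[
l_j=N^{s_j}\xi_j\ \ (j\ge1),\qquad\xi_0=-\sum_{j\in I}\xi_j,\qquad l_0=N\xi_0-\sum_{j\ge1,\ j\notin I}N^{s_j}\xi_j.
\]
Let $U$ be the set of $(\xi_1,\dots,\xi_k)$ with $\xi_j\in\Z^d$ for $j\in J$ and $\xi_j\ne0$ for $j\notin J$, including $j=0$. Let $R(\xi)$ be the largest of the numbers $\scal{\xi_j}$, for all $j$, and $|\xi_j|^{-1}$, for $j\notin J$. Put $e_*=\sigma-\frac d2\sum_{j\ge1}s_j$.

Expand $m_0(l_0)$ by Taylor's formula around $N\xi_0$, and insert the homogeneous expansions of the symbols at all legs outside $J$. Each order in Taylor's formula gains a fixed power of $N$, because $s_j<1$ for $j\notin I\cup\{0\}$. The homogeneous expansions gain arbitrarily large powers, because $s_j>0$ for $j\notin J$. Truncating at a sufficiently high order, we find $C,\eps,\delta_0>0$, depending only on $s$ and $W$, such that
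\begin{equation}\label{e:asym}
W(l)=\sum_{e\ge e_*}N^eW_e(\xi)+O\bigl(R(\xi)^CN^{e_*-\eps}\bigr)\qquad\text{if }R(\xi)\le N^{\delta_0}.
\end{equation}
The sum is finite, and the $W_e$ are continuous on $U$ and independent of $N$. The finitely many terms with $e<e_*$ have been absorbed in the error.

Suppose first that every $W_e$ vanishes on $U$. The set $\Gamma(s,\delta,N)$ has $O(N^{2(\sigma-e_*)+kd\delta})$ points, and $R\lesssim N^\delta$ on it when $\delta$ is small. The sum in \eqref{e:local} is then $O(N^{2\sigma-2\eps+(2C+kd)\delta})$. This proves \eqref{e:local} for small $\delta$.

Otherwise, take the largest $e$ for which $W_e$ is nonzero at some point of $U$. Freeze the coordinates in $J$, and let the others range over a small neighbourhood of that point. For large $N$ this gives $\gtrsim N^{2(\sigma-e_*)}$ points of $\Gamma_k$, all of size $O(N)$. On them $|W|\gtrsim N^{e_*}$ by \eqref{e:asym}. Thus $\dd_{C'N}\gtrsim N^\sigma$ for a fixed power of two $C'$, which proves the claim.
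\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
We build a nonlinearity with the same $V_k$ as $F$ whose output is always at the highest frequency. For $\mathbf M=(M_0,\dots,M_k)$ with $M_0=\max_jM_j$, put
\[
g_{\mathbf M}(l)=\frac{k+1}{\#\{j:M_j=M_0\}}\,c(l_0)V_k(l)\prod_{j=0}^k\varphi_{M_j}(l_j),\qquad g_k=\sum_{\mathbf M}g_{\mathbf M}.
\]
Then $g_k$ is symmetric in the legs $1,\dots,k$, and $\Sym[g_k/c(l_0)]=V_k$.

Write $N=M_0$ and regard $g_{\mathbf M}$ as a function of $l_1,\dots,l_k$. The $k$-linear operator with this symbol has the form
\[
G_{\mathbf M}(u_1,\dots,u_k)(x)=\int_{(\T^d)^k}\mathcal H(y)\prod_{i=1}^k\tilde\Delta_{M_i}u_i(x-y_i)\,dy.
\]
Here $\tilde\Delta_M$ is the sum of $\Delta_M$ and its neighbours, and $\mathcal H$ has Fourier coefficients $g_{\mathbf M}$. Parseval's identity, \eqref{e:dN} and Lemma~\ref{lem:gap} give
\[
\|\mathcal H\|_{L^2}\lesssim\dd_{2N}N^{-d/2-r}\prod_{i\ge1}M_i^{d/2+r}\lesssim N^{\sigma-\eps-d/2-r}\prod_{i\ge1}M_i^{d/2+r}.
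\]
As a function on $\R^{kd}$, $g_{\mathbf M}$ is supported in $\{|l_i|\le2M_i\}$. Since $M_i\le M_0$, it satisfies $|\partial^\alpha g_{\mathbf M}|\lesssim_\alpha N^C\prod_iM_i^{-|\alpha_i|}$ with $C$ independent of $\alpha$. Fix $\delta>0$. By Poisson summation and integration by parts, $\mathcal H$ is $O(N^{-\infty})$ outside the set where $|y_i|\le N^\delta/M_i$ for all $i$. On that set we use the Cauchy--Schwarz inequality. This gives
\[
\|\mathcal H\|_{L^1}\lesssim N^{\sigma-r-d/2-\eps+kd\delta/2}\prod_{i\ge1}M_i^r.
\]
For small $\delta$ and $\kappa$ it follows that
\[
\|G_{\mathbf M}(u_1,\dots,u_k)\|_{L^\infty}\lesssim N^{\sigma-r-d/2-3\eps/4}\prod_i\|u_i\|_{r-2\kappa}.
\]
The output has frequencies in the support of $\varphi_N$, and there are $O((\log2N)^k)$ tuples with $M_0=N$. Hence $G_0(u)=\sum_k\sum_{\mathbf M}G_{\mathbf M}(u,\dots,u)$ is a bounded polynomial map from $\CC^{r-2\kappa}$ to $\CC^{r-\sigma+(d+\eps)/2}$.

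Wick ordering amounts to averaging over an imaginary Gaussian shift. We therefore set
\[
G(u)=\int G_0(u+iz)\,\mu(dz),\qquad G^L(u)=\int\chi_LG_0\bigl(\chi_L(u+iz)\bigr)\,\mu(dz).
\]
These maps are real. The norm $\|z\|_{r-\kappa}$ has all moments, so the required bounds hold with $\Theta=\frac d2+\frac\eps4$ and $\kappa\le\frac\eps4$. Formula \eqref{e:div} applies to $G^L$ with $g_k$ in place of $f_k$. Thus $\Div_\mu G^L=\Div_\mu F^L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:couple}]
We may assume that $\frac d2<\Theta<\frac{d+\sigma}2$. Write $u_i=Z+v_i$, with lifetime $\zeta_i$, and let $\CN$ be the nonlinearity in the equation for $v_2$. Fix $s\in(t_2,T)$ and put $T_1=(s+T)/2$. We construct an adapted control which steers $u_2(s)$ to $u_1(T)$.

\emph{The target path.} Let $\phi$ be smooth, with $\phi(s)=1$ and $\phi=0$ on $[T_1,T]$. On $\{s<\zeta_1\wedge\zeta_2\}$ put
\[
w_t=v_1(t)+\phi(t)e^{-(t-s)\lambda(D)}(v_2(s)-v_1(s)),\qquad b=\CL w+\CN(w).
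\]
Then $w_s=v_2(s)$. For $t\ge T_1$ we have $w=v_1$, and $b$ equals $0$ or $\pm G(u_1)$. Let $\tau$ be the first time $t\ge s$ at which
\[
R_t+\|v_1(t)\|_X+\|v_2(s)\|_X+\|G(u_1(t))\|_{r-\sigma+\Theta}\ge R,
\]
with $\tau=s$ if $\zeta_1\wedge\zeta_2\le s$. We work on $[s,\tau\wedge T)$, where $b$ is bounded in $X'$. The constants below are deterministic and may depend on $R$, $s$ and $T$.

\emph{The error.} With $K_0$ large, set
\[
K(t)=K_0(T-t)^{-1/\sigma},\qquad\omega(t)=(T-t)^{(\Theta-\beta)/\sigma}.
\]
We look for a continuous path $\rho$ with $\|\rho_t\|_X\le\omega(t)$ such that
\begin{equation}\label{e:fix}
\rho_t=(1-\chi_{K(t)})y_t,\qquad y_t=\int_s^te^{-(t-t')\lambda(D)}z_{t'}\,dt',\qquad z=\CN(w)-\CN(w+\rho)-b.
\end{equation}
For $\rho$ in this ball, split $z=z'+z''$ with $z''_t=-\one_{t\ge T_1}b_t$. Since $\omega$ is bounded below on $[s,T_1]$,
\begin{equation}\label{e:z}
\|z'_t\|_{X'}\lesssim\omega(t),\qquad\|z''_t\|_{r-\sigma+\Theta}\lesssim1.
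\end{equation}
If $K_0\ge4$, $M\ge K(t)/4$ and $t'\le t$, then $\omega(t')\le\omega(t)(1+(t-t')M^\sigma)^{(\Theta-\beta)/\sigma}$. Hence \eqref{e:heat} gives, for such $M$,
\begin{equation}\label{e:y}
M^{r+\beta}\|\Delta_My_t\|_{L^\infty}\lesssim M^{\beta-\vartheta}\omega(t)+M^{\beta-\Theta}\lesssim K_0^{\beta-\vartheta}\omega(t),
\end{equation}
with constants independent of $K_0$. Only these blocks contribute to $(1-\chi_K)y$. For large $K_0$, the map defined by \eqref{e:fix} thus preserves the ball. The same estimate for differences, in which $b$ cancels, shows that it is a contraction for the norm $\sup_t\|\rho_t\|_X/\omega(t)$. Its fixed point is a limit of adapted iterates, so it is adapted. We now fix $K_0$, so that $\omega\simeq K^{\beta-\Theta}$.

\emph{The control.} By \eqref{e:fix},
\[
\CL(w+\rho)+\CN(w+\rho)=h,\qquad h=-\chi_Kz-(\partial_t\chi_K)y.
\]
The frequencies of $h$ are at most $2K$. For $M\lesssim K$, \eqref{e:z} gives
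\[
\|\Delta_Mz\|_{L^\infty}\lesssim M^{\sigma-r}\bigl(M^{-\vartheta}K^{\beta-\Theta}+M^{-\Theta}\bigr)\lesssim M^{\sigma-r-\Theta}.
\]
Since $\dot K/K\simeq K^\sigma$, \eqref{e:y} gives $\|(\partial_t\chi_K)y\|_{L^\infty}\lesssim K^{\sigma-r-\Theta}$. Thus $h$ is bounded in $\CC^{r-\sigma+\Theta}$, and it satisfies \eqref{e:cost} with a deterministic constant.

Extend $h$ by zero outside $[s,\tau\wedge T)$. By Girsanov's theorem, $\eta^h=\eta+q(D)^{-1}h$ is a white noise under a measure $\mathbb Q$ which is equivalent to $\P$ and agrees with it on $\mathcal F_s$. Let $\CS$ be the solution map for the equation of $u_2$. Put $U=\CS_{T-s}(u_2(s),\eta^h(s+\cdot))$, with $U=\dagger$ if $\zeta_2\le s$. By \eqref{e:Markov}, the law of $U$ on $\CE$ under $\mathbb Q$ is $\Law_T(u_2)$.

On $\{\tau>T\}$, the path $w+\rho$ is continuous on $[s,T]$, starts at $v_2(s)$ and ends at $v_1(T)$. By the pathwise convergence stated before \eqref{e:Markov}, $U=u_1(T)$ almost surely on this event. So if $\Law_T(u_2)(E)=0$, then $\P(u_1(T)\in E,\ \tau>T)=0$. Letting $R\to\infty$ replaces the event $\{\tau>T\}$ by $\{\zeta_1>T,\ \zeta_2>s\}$. Letting $s\downarrow t_2$ proves the lemma.
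\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gen}]
Hermite polynomials diagonalise $\CG_0$, and the relevant eigenvalues are $O(N^\sigma)$. For $\nabla_{F^L}$ we use creation and annihilation operators, as is done for the Burgers generator in \cite{GP}. We treat one degree $k$ and suppress tensor indices.

Let $x_l=c(l)^{-1/2}\hat u(l)$ and $\partial_l=\partial/\partial x_{-l}$, and let $\pi_l$ be Wick multiplication by $x_l$. Multiplication by a Wick product of the $x_{l_i}$ is the product of the operators $\pi_{l_i}+\partial_{l_i}$, with all derivatives moved to the right. Hence
\begin{gather*}
\nabla_{F^L}=\sum_{0\in I\subset\{0,\dots,k\}}\ \sum_{l\in\Gamma_k}b_0(l)\prod_{j\notin I}\pi_{l_j}\prod_{i\in I}\partial_{l_i},\\
b_0(l)=\frac{f_k(l)}{c(l_0)}\prod_{j=0}^kc(l_j)^{1/2}\chi(l_j/L).
\end{gather*}
Let $b_i$ be $b_0$ with the legs $0$ and $i$ exchanged, and fix $I$. Since derivatives commute, we may replace $b_0$ by $|I|^{-1}\sum_{i\in I}b_i$. We may also restrict the sum to $|l_i|\le N$ for $i\in I$.

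View this kernel as a matrix from the variables $(l_i)_{i\in I}$ to the variables $(l_j)_{j\notin I}$. On each Wiener chaos, our operator applies the matrix to $|I|$ variables of the chaos kernel, symmetrises, and multiplies by a combinatorial constant. It therefore suffices to bound the $\ell^2$ operator norm of the matrix.

Consider the region where no leg in $I^c$ has maximal frequency; this includes the case $I^c=\emptyset$. There we write
\[
\sum_{i\in I}b_i=\sum_{i=0}^kb_i-\sum_{i\notin I}b_i.
\]
All frequencies in this region are at most $N$, and the full sum equals $(k+1)V_k\prod_jc(l_j)^{1/2}\chi(l_j/L)$. Its Hilbert--Schmidt norm is thus $O(\dd_N)$. Outside this region we keep the sum over $i\in I$.

Each remaining term is a kernel $b_i$, restricted to a set on which $|l_i|\le N$ and on which a leg of maximal frequency lies in the group, $I$ or $I^c$, that does not contain $i$. Relabel the legs so that $i=0$. The matrix is block diagonal in $p=\sum_{j\in I}l_j$, so its norm is at most the largest Hilbert--Schmidt norm of a block. Up to a sum over monomials and permutations,
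\[
|b_0(l)|^2\lesssim\scal{l_0}^{2(r+n_0)+d}\prod_{j\ge1}\scal{l_j}^{-d-2r_j}.
\]
For fixed $p$, the frequencies in each group have a prescribed sum. One constraint determines $l_0$, and the other determines a leg of maximal frequency. The region $\scal{l_j}\simeq M_j$ therefore has $O(M^{-d}\prod_{j\ge1}M_j^d)$ points, where $M=\max_jM_j$. By Lemma~\ref{lem:sum}, the squared Hilbert--Schmidt norm of the block is bounded by a multiple of
\[
\sum_{M_0\lesssim N}M_0^{2(r+n_0)+d}M_0^{2\kappa-d-2A}=\sum_{M_0\lesssim N}M_0^{2(\sigma-\theta+\kappa)}\lesssim N^{2\sigma}.\qedhere
\]
\end{proof}

\appendix

\section{On Besov spaces}

We use the following standard estimates, see \cite[Chapter~2]{BCD}. A symbol of order $n$ maps $\CC^\alpha$ to $\CC^{\alpha-n}$. There is $c_0>0$ such that
\begin{equation}\label{e:heat}
\|e^{-t\lambda(D)}\Delta_Mf\|_{L^\infty}\lesssim e^{-c_0tM^\sigma}\|\Delta_Mf\|_{L^\infty}.
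\end{equation}
Both facts follow by rescaling the symbol on the support of $\varphi_M$ and bounding the $L^1$-norm of its kernel. If $\alpha_i+\alpha_j>0$ for all $i\ne j$, then iterating the usual product estimate gives
\begin{equation}\label{e:prod}
\Bigl\|\prod_if_i\Bigr\|_{\min_i\alpha_i-\kappa}\lesssim\prod_i\|f_i\|_{\alpha_i}.
\end{equation}
Finally, if $\psi$ is smooth and supported in an annulus, $0<\eps<1$ and $N$ is large, then
\begin{equation}\label{e:comm}
\|\psi(D/N)(g\prec f)-g\,\psi(D/N)f\|_{L^\infty}\lesssim N^{-\alpha-\eps}\|g\|_\eps\|f\|_\alpha.
\end{equation}
Indeed, only the blocks $\Delta_Mf$ with $M\simeq N$ contribute to either term. One then integrates the bound $|\chi_{M/8}g(y)-g(x)|\lesssim(N^{-\eps}+|x-y|^\eps)\|g\|_\eps$ against the kernel of $\psi(D/N)$.

\section{On Gaussian polynomials}

Let $W$ belong to the sum of the Wiener chaoses of order at most $p$. By hypercontractivity, all its $L^s$-norms with $1\le s<\infty$ are comparable. The Carbery--Wright inequality \cite[Theorem~8]{CW} states that, if $W\ne0$,
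\begin{equation}\label{e:CW}
\P\bigl(|W|\le\eps\|W\|_{L^2}\bigr)\le C_p\,\eps^{1/p},\qquad\eps>0.
\end{equation}
It is proved there for polynomials in finitely many variables, with a constant independent of the dimension. It extends to our setting by approximation in $L^2$.

For $\xi$ in the complexified first chaos, one has $\xi W=\xi\diamond W+\mathrm D_\xi W$. Here $\diamond$ is the Wick product, and $\mathrm D_\xi$ is the derivation given on the first chaos by $\mathrm D_\xi\xi'=\E[\xi\xi']$. If the $\xi_l$ are orthogonal elements of the first chaos and the $W_l$ are as above, then
\begin{equation}\label{e:wick}
\|\mathrm D_\xi W\|_{L^2}\lesssim\|\xi\|_{L^2}\|W\|_{L^2},\qquad\Bigl\|\sum_l\xi_l\diamond W_l\Bigr\|_{L^2}^2\lesssim\sum_l\|\xi_l\|_{L^2}^2\|W_l\|_{L^2}^2.
\end{equation}
The constants depend only on $p$. These bounds express the fact that contraction and symmetrisation are bounded on Hilbert tensor powers, see \cite{Jan}.

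\section{On a dyadic sum}

Call $(M_0,\dots,M_k)$ admissible if some $l\in\Gamma_k$ satisfies $M_j\le\scal{l_j}<2M_j$ for all $j$, and write $M=\max_jM_j$. At least two of the $M_j$ are then comparable to $M$. For fixed $l_0$, the number of such $l$ is therefore $O(M^{-d}\prod_{i\ge1}M_i^d)$.

\begin{lemm}\label{lem:sum}
If $B>-d/2$ and $\kappa>0$ is small, then, summing over admissible tuples,
\[
\sum_{M_1,\dots,M_k}M^{\kappa-d}\prod_{i=1}^kM_i^{-2r_i}\lesssim M_0^{2\kappa-d-2A}.
\]
\end{lemm}

\begin{proof}
The product is monotone in each $M_i\in[1,M]$. It is therefore $O(M^{-2\sum_{i\in S}r_i})$ for a set $S$ containing the legs $i\ge1$ with $M_i\simeq M$. There is at least one such leg, and there are at least two if $M/M_0$ is large. So the product is $O(M_0^{-2A})$ if $M\simeq M_0$, and $O(M^{-2B})$ otherwise. Each value of $M$ occurs for $O((\log2M)^k)$ tuples. The claim follows from $d+2B>2\kappa$ and $B\ge A$.
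\end{proof}

\end{document}
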